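\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,microtype}
\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{quest*}{Question}
\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\z}{\mathbf z}
\newcommand{\p}{\mathbf p}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PMap}{PMap}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Mapping classes realized by diffeomorphisms]{Surface groups of mapping classes\\ realized by diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bestvina, Church and Souto used Milnor's inequality to show that no finite index subgroup of the point-pushing group is realized by diffeomorphisms. We prove the converse for every surface group of mapping classes of a marked surface: a finite index subgroup is realized if and only if Milnor's inequality holds at each marked point. No passage to a subgroup is needed if the surface group has genus at least $4$ and acts trivially on homology modulo some $m\ge3$. As a corollary, the Atiyah--Kodaira double covers admit invariant flat connections.
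\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a closed oriented surface and $\z=\{z_1,\dots,z_k\}$ a nonempty set of marked points with $\chi(\Sigma\setminus\z)<0$. We write $\Diff_+(\Sigma,\z)$ for the group of orientation-preserving smooth diffeomorphisms fixing each $z_j$, and $\PMap(\Sigma,\z)$ for its group of components. Let $S$ be a closed oriented surface of genus $h\ge2$. A homomorphism
\[\rho\colon\pi_1(S)\to\PMap(\Sigma,\z)\]
is the monodromy of a $\Sigma$--bundle over $S$ with $k$ disjoint sections. It lifts to $\Diff_+(\Sigma,\z)$ exactly when the bundle has a flat connection for which these sections are parallel.

The whole mapping class group does not lift in general, by work of Morita \cite{Morita} and Markovi\'c \cite{Markovic}; see \cite{MT} for a survey. Bestvina--Church--Souto \cite{BCS} found a surface group which does not lift. They proved that no finite index subgroup of the point-pushing group $\pi_1(\Sigma,z)$ lifts when $\Sigma$ has genus at least $2$. Their obstruction makes sense for every $\rho$ (see also \cite{Baykur}). Let $e_j(\rho)$ be the Euler number of the normal bundle of the $j$th section. If $\rho$ lifts then this bundle is flat, and Milnor's inequality \cite{Milnor} gives
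\begin{equation}\label{milnor}
|e_j(\rho)|\le h-1\qquad(j=1,\dots,k).
\end{equation}
In a finite cover both sides are multiplied by the degree. We prove that this accounts for every surface group for which the conclusion of their theorem holds:

\begin{sat}\label{virtual}
A homomorphism $\rho\colon\pi_1(S)\to\PMap(\Sigma,\z)$ lifts to $\Diff_+(\Sigma,\z)$ on some finite index subgroup if and only if it satisfies \eqref{milnor}.
\end{sat}

This follows at once from a more precise statement.

\begin{sat}\label{main}
Assume that $h\ge4$ and that $\rho$ acts trivially on $H_1(\Sigma;\BZ/m\BZ)$ for some $m\ge3$. Then $\rho$ lifts to $\Diff_+(\Sigma,\z)$ if and only if it satisfies \eqref{milnor}.
\end{sat}

The homology here is that of the closed surface. The hypothesis is therefore empty when $\Sigma$ is a sphere. It also holds whenever $\rho$ takes values in a pure surface braid group, and in particular in the point-pushing group.

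It is shown in \cite{BCS} that for $n\ge3$ the Atiyah--Kodaira bundle $M_n$ has no flat connection invariant under its deck transformation of order $n$. We find that the restriction on $n$ is necessary:

\begin{sat}\label{AK}
The Atiyah--Kodaira bundle $M_2$ admits a flat connection invariant under its deck involution.
\end{sat}

The closest earlier positive results allow the base to change. Kotschick--Morita \cite{KM} made every surface bundle over a surface flat by adding handles with trivial monodromy, and Bowden \cite{Bowden} constructed flat bundles having closed leaves with nontrivial normal bundle. Like them, we cancel an error by writing it as a product of commutators. Since we cannot add handles, we must first move the error to a place where handles of the given base act trivially.

Here is the plan of the proof. We cut $S$ along a curve, and cut $\Sigma$ into pieces on which the remaining monodromy is irreducible. After adding at most one marked point to a piece, some simple closed curve has pseudo-Anosov monodromy on it (Section~\ref{extra}). We then choose representatives so that the error in the surface relation preserves the leaves of its lamination. The pseudo-Anosov map shrinks such an error, and a small error can be carried to the punctures (Section~\ref{pA}). In Section~\ref{proof} we find a holonomy along the cut which suits all the pieces at once. Milnor's inequality enters only when the punctures are filled in (Section~\ref{defects}).

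Our argument needs the pieces and their punctures not to be permuted, and it needs a few spare handles. We do not settle the following.

\begin{quest*}
Does every $\rho$ satisfying \eqref{milnor} lift to $\Diff_+(\Sigma,\z)$?
\end{quest*}

\section{A few facts about defects}\label{defects}
From now on $\rho$ is as in Theorem~\ref{main} and satisfies \eqref{milnor}. All maps preserve orientation, and closeness of maps is uniform closeness. Choose standard generators $\alpha_i,\beta_i$ of $\pi_1(S)$. A \emph{system} is a choice of representatives $a_i,b_i$ of their images. Its \emph{defect} $\Delta$ is defined by
\begin{equation}\label{defect}
b_1a_1b_1^{-1}=w\,\Delta\,a_1,\qquad w=[a_2,b_2]\cdots[a_h,b_h].
\end{equation}
We are looking for a smooth system with $\Delta=\Id$.

The defect of a smooth system is isotopic to the identity relative to $\z$, uniquely up to homotopy \cite{ES}. The isotopy lifts $d\Delta|_{z_j}$ to the universal cover of $\GL_2^+\BR$. The expression of $\Delta$ as a product of commutators gives a second lift, and up to a sign convention the difference of the two is $e_j(\rho)$. Thus, if $\Delta$ is the identity near $z_j$ and near the boundary of a disc about $z_j$, the number of Dehn twists it makes in between is $\pm(e_j(\rho)-e)$. Here $e$ is the Euler number of the action on directions at $z_j$.

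We will use four facts repeatedly.

\smallskip\noindent\textbf{Absorbing.} An element of the identity component of the group of compactly supported diffeomorphisms of an open annulus is a product of two commutators \cite{BIP}. Suppose that $\Delta$ restricts to such an element $[u_2,v_2][u_3,v_3]$ on an annulus where $a_2,b_2,a_3,b_3$ are the identity. Multiplying these four maps by $u_2,v_2,u_3,v_3$ removes the defect there. If the other handles move the annulus, we first conjugate $u_i,v_i$ by the product of their commutators; in our applications there is always room for this.

\smallskip\noindent\textbf{Dragging.} Let $\Delta=\Delta'G$ with $G$ isotopic to the identity, and put $v=Ga_1$. Replacing $a_1,b_1$ by $v^na_1v^{-n}$ and $b_1a_1^nv^{-n}$ gives a system with defect
\begin{equation}\label{drag}
\Delta'\,v^nGv^{-n}.
\end{equation}

\smallskip\noindent\textbf{Contractions.} A map is \emph{contracting} at a puncture if it maps a disc about the puncture into its interior and the iterates of this disc shrink to the puncture. Two such maps $d_1,d_2$ which differ only inside such a disc are conjugate by $\lim d_2^nd_1^{-n}$. The conjugacy is supported in the disc, and is smooth off the puncture if the $d_i$ are. In particular, by a conjugacy we can make a contracting map a homothety near the puncture, or insert Dehn twists in one of its fundamental annuli.

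\smallskip\noindent\textbf{Purity.} Let a mapping class fix the marked points and act trivially on the homology modulo $m$ of the closed surface. If it preserves a multicurve, then it preserves each curve with its sides, and on each complementary component it is trivial or of infinite order (compare \cite{Ivanov}). Indeed, on the dual graph it fixes every vertex with genus or a marked point, and hence every vertex of valence at most $2$. By Serre's lemma it acts trivially on the homology of the graph, so it acts trivially on the graph. Serre's lemma also gives the second claim, except on spheres, where three fixed points suffice.

\smallskip
Let $S'$ be $S$ cut along $\alpha_1$. It has genus $h-1\ge3$ and boundary loops $\delta=\alpha_1$ and $\delta'=\beta_1\alpha_1\beta_1^{-1}$. Let $\CC$ be a maximal multicurve in $\Sigma\setminus\z$ invariant under $\rho(\pi_1(S'))$. A \emph{piece} is a component of $\Sigma\setminus(\CC\cup\z)$. We write it as $F\setminus\p$, with $F$ closed and $\p$ finite and nonempty. The induced homomorphism $\rho_F\colon\pi_1(S')\to\PMap(F,\p)$ preserves no multicurve.

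Say that a pair $(d,d')$ of diffeomorphisms of $F\setminus\p$ \emph{bounds} if $\rho_F$ lifts to a smooth action $\Phi$ on $F\setminus\p$ with two properties:
\begin{itemize}
\item $\Phi(\delta)$ and $\Phi(\delta')$ are conjugate to $d$ and $d'$ by diffeomorphisms isotopic to the identity;
\item near each puncture $\Phi(\gamma)$ is the homothety of ratio $2^{-\iota(\gamma)}$, where $\iota$ is the intersection number with an embedded arc joining the two boundary components of $S'$.
\end{itemize}

\begin{prop}\label{glue}
Let $f,t$ be diffeomorphisms representing $\rho(\alpha_1),\rho(\beta_1)$ such that $f$ and $tft^{-1}$ preserve $\CC$. If $(f,tft^{-1})$ bounds on every piece, then $\rho$ lifts to $\Diff_+(\Sigma,\z)$.
\end{prop}
\begin{proof}
We have an action $\Phi$ on the union of the pieces, with $\Phi(\delta)=\kappa f\kappa^{-1}$ and $\Phi(\delta')=\kappa'tft^{-1}\kappa'^{-1}$. Alter $\kappa,\kappa'$ and $\Phi(\alpha_i),\Phi(\beta_i)$, $i\ge2$, near $\CC\cup\z$ so that they become diffeomorphisms of $\Sigma$. Their classes are determined up to Dehn twists along $\CC$. So we may take $\kappa,\kappa'$ isotopic to the identity and the others in the classes prescribed by $\rho$. With $a_1=\kappa f\kappa^{-1}$ and $b_1=\kappa't\kappa^{-1}$ we obtain a system whose defect is supported as near $\CC\cup\z$ as we please. The defect is isotopically trivial, so it makes no twist along any curve of $\CC$.

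Fix a curve of $\CC$, and let $\iota_1,\iota_2$ be the classes belonging to its two sides. The first vanishes on a subsurface of $S'$ of genus $h-1$, and both vanish on a subsurface of genus $h-2\ge2$. Change generators by a homeomorphism of $S'$, which does not affect the defect, so that both vanish on $\alpha_2,\beta_2,\alpha_3,\beta_3$. The maps $a_2,b_2,a_3,b_3$ are then the identity on a fixed annulus $A$ about the curve, except on a much thinner annulus. Make them the identity on the thinner annulus as well. Restore their classes using powers of a single Dehn twist supported near $\partial A$; these twists do not change the commutators. The defect is still supported very near the curve, and we absorb it. The maps representing $\pi_1(S')$ have changed only near this curve, so we can treat all the curves in turn.

In the same way, near $z_j$ we may assume that the defect is supported inside a disc $D$ on which $a_2,b_2,a_3,b_3$ are the identity. We may also assume that all the $a_i,b_i$ are the identity near $z_j$. By \eqref{milnor} and \cite{Milnor} there is a representation $\ell\colon\pi_1(S)\to\GL_2^+\BR$ with Euler number $e_j(\rho)$. Consider a model system on $\BR^2$ in which $a_1=\ell(\alpha_1)$ and $b_1=\ell(\beta_1)$, while the other maps are supported in the unit disc and agree with $\ell$ near $0$. Its defect is the identity near $0$. We can therefore write it as $\Delta'G$, where $G$ is compactly supported in $\BR^2\setminus0$ and $\Delta'$ is the identity near the unit disc. Multiplying $\ell(\alpha_1)$ by a positive scalar changes neither this defect nor the Euler number. Choose the scalar so large that $\ell(\alpha_1)$ moves the support of $G$ off itself and off the unit disc.

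Now alter $a_1,b_1$ near $z_j$ to have these linear germs, and then insert a very small copy of the remaining model maps. After \eqref{drag} with $n=1$, the part of the defect in $D$ is supported in an annulus on which $a_2,b_2,a_3,b_3$ are the identity. It makes no twist, by the choice of $\ell$, and we absorb it.
\end{proof}

\section{Pairs of laminations}
Consider a hyperbolic surface of finite area, possibly with geodesic boundary. Our geodesic laminations are compact. They consist of minimal components and finitely many isolated leaves which spiral onto closed leaves, always with the same handedness. A topological lamination \emph{represents} $\lambda$ if its lifted leaves are uniform quasigeodesics which correspond bijectively, through their endpoints, to the lifted leaves of $\lambda$. A pair $(L,L')$ of such laminations is \emph{taut} if in the universal cover:
\begin{itemize}
\item leaves with the same endpoints coincide;
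\item leaves with linked endpoints meet exactly once, in a chart where $L$ is horizontal and $L'$ is vertical;
\item all other leaves are disjoint.
\end{itemize}
Geodesic pairs are taut. A \emph{thickening} of an isolated leaf is a $C^1$ foliation of a neighborhood of it, with a transverse parameter vanishing on the leaf. The next lemma adapts the construction of pseudo-Anosov maps in Casson--Bleiler \cite{CB}.

\begin{lem}\label{pair}
Two taut pairs representing the same pair of geodesic laminations differ by a homeomorphism isotopic to the identity. If the pairs are $C^1$ and cross transversely, the homeomorphism can be chosen to match given thickenings near given compact segments of the spiralling leaves, dividing the parameter by $4$.
\end{lem}
\begin{proof}
There are no crossings near a common minimal component, so the set of crossings is compact and totally disconnected. Crossings correspond to linked pairs of leaves. This gives a homeomorphism between the two sets of crossings. It preserves the order along each leaf, which can be read off from the endpoints.

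Cover the crossings of the first pair by finitely many small disjoint product boxes. The crossings in a box are those of an interval of leaves of $L$ with an interval of leaves of $L'$. The corresponding crossings of the second pair also span a box. These boxes are disjoint, since two which met would share a crossing. Our map is a product on the crossings in each box, and we extend it as a product.

Add a thin flow box on each minimal component containing no crossing, and a flow box for the second pair meeting the corresponding leaves. If these boxes are thin enough, any passage of a leaf through one of them is far from its other passages through boxes. The order of passages along each leaf is then the same for both pairs.

Every half-leaf now meets a box. Outside the boxes, $L\cup L'$ consists of finitely many families of parallel compact arcs. After subdividing these families, we can enclose them in disjoint bands in both pairs. Extend the map over each band by interpolating between its two ends. For the last assertion, use charts adapted to the thickenings and the same transverse map in all the boxes concerned.

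We have embedded a compact subsurface containing $L\cup L'$. The embedding lifts equivariantly, so it is homotopic to the inclusion, and it preserves the sides of the leaves. Fill in the complementary discs and once-punctured discs. By the theorems of Baer and Epstein \cite{Epstein}, the result extends to a homeomorphism isotopic to the identity.
\end{proof}

Let $F\setminus\p$ be a piece and $V\supset\p$ a finite set. Let $\nu$ be a minimal filling lamination in $F\setminus V$, and let $Z\in\PMap(F,V)$. A homeomorphism $d$ of $(F,\p)$ \emph{fits} $(\nu,Z)$ if $\nu$ is represented by a lamination $L$ such that $(L,dL)$ is taut and $d$ agrees on $L$ with a representative of $Z$. We say that $d$ is \emph{adapted} to $(\nu,Z)$ if some homeomorphism which fits $(\nu,Z)$ is a limit of conjugates of $d$. Here the conjugating maps must be isotopic to the identity relative to $\p$.

\section{Pieces with a pseudo-Anosov curve}\label{pA}

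\begin{prop}\label{meat}
Let $\hat\rho\colon\pi_1(S')\to\PMap(F,V)$ be a lift of $\rho_F$ whose image is not virtually cyclic. Assume that some nonseparating simple closed curve has pseudo-Anosov image. Then there are minimal filling laminations $\nu,\nu'$ with the following property. If $d,d'$ are adapted to $(\nu,\hat\rho(\delta))$ and $(\nu',\hat\rho(\delta'))$, then every pair of diffeomorphisms of $F\setminus\p$ which are contracting at the punctures and close enough to $(d,d')$ bounds.
\end{prop}

We use the north--south dynamics of a pseudo-Anosov class $A$ on projective measured laminations. We also use that the stabilizer of either of its laminations $\lambda^\pm$ is virtually cyclic \cite{Ivanov}. In particular $B\lambda^+\ne\lambda^\pm$ unless $\langle A,B\rangle$ is virtually cyclic.

Call a simple loop \emph{dual} to $\alpha$ if it crosses $\alpha$ once. The loops dual to a nonseparating $\alpha$ generate $\pi_1(S')$. For train tracks see \cite{PH}.

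\begin{lem}\label{tracks}
There are dual loops $\alpha,\beta$ with images $X,Y$, and a filling train track $\tau$ with tie neighborhood $N$, such that:
\begin{enumerate}
\item $X$ is pseudo-Anosov and $\langle X,Y\rangle$ is not virtually cyclic;
\item $X\tau$ and $Y\tau$ are isotopic to tracks $\tau_X,\tau_Y$ inside $N$, transverse to the ties, which cross transversely and without bigons;
\item each branch of $\tau_X$ runs at least three times over every branch of $\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
Two jointly filling measured laminations $\xi,\eta$ are the horizontal and vertical laminations of a quadratic differential $q(\xi,\eta)$, which depends continuously on them \cite{GM}. The number $\sigma(\xi,\eta)$ of its zeros outside $V$ depends only on their projective classes and is lower semicontinuous.

Among the pseudo-Anosov images of nonseparating simple loops, choose $A$ with $\sigma(\lambda^+,\lambda^-)$ maximal. Choose a dual loop whose image $B$ satisfies $B\lambda^+\ne\lambda^\pm$. For large $n$ the class $BA^n$ is pseudo-Anosov, and its laminations converge to $B\lambda^+$ and $\lambda^-$. It too is the image of a nonseparating simple loop, so $\sigma(B\lambda^+,\lambda^-)\le\sigma(\lambda^+,\lambda^-)$. Put $\lambda_l=A^lB\lambda^+$. After scaling, $q(\lambda_l,\lambda^-)$ converges to $q=q(\lambda^+,\lambda^-)$ and has no more zeros than $q$. Hence it lies in the stratum of $q$ for large $l$.

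A triangulation of $q$ by saddle connections therefore persists, and its dual track carries $\lambda_l$ with weights converging to those of $\lambda^+$. As $q$ has no horizontal saddle connection, any finite splitting sequence of this track along $\lambda^+$ is also followed by $\lambda_l$ for large $l$. Thus $\lambda_l\to\lambda^+$ in the Hausdorff topology.

Slit $q$ along long initial segments of its horizontal separatrices. This gives the tie neighborhood $N$ of a track $\tau$ which $A$ carries into itself, stretching every branch. We position $N$ to contain the geodesic lamination $\lambda^+$ in its interior, transversely to the ties. Fix $l$ so large that the same holds for $\lambda_{l+1}$ and $\lambda_l$. These laminations are distinct, so sufficiently fine tracks approximating them cross transversely and without bigons.

A track obtained in this way from $\lambda^+$ carries $A^n\tau$ for all large $n$, because any two such tracks have a common splitting \cite[\S3]{Agol}. For large $n$ our two fine tracks therefore carry $X\tau$ and $Y\tau$, with arbitrarily long branches, where
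\[X=A^{l+1}BA^n,\qquad Y=A^lBA^n.\]
These are the images of a pair of dual loops, and they generate $\langle A,B\rangle$.
\end{proof}

\subsection*{An expanding attractor}
Measure the length of a path transverse to the ties by projecting it to $\tau$. Represent $X$ by a map $x$ which carries $N$ diffeomorphically onto a very thin neighborhood of $\tau_X$. We require that it contract ties into ties and multiply lengths by at least $2$. The components of $F\setminus N$ are discs, and $x^{-1}$ maps each well inside another. Choose $x$ so that each of them contains a single periodic point, a \emph{source}, whose orbit attracts the disc under $x^{-1}$. The points of $V$ are among the sources.

The set $\Lambda=\bigcap_n x^n(N)$ is an expanding attractor \cite{Williams}, and its complement is the union of the basins of the sources. It is minimal by Lemma~\ref{tracks}(3). Two lifted leaves with the same endpoints would bound a strip of ties, and so would all their preimages. Since $x$ contracts ties, they coincide. Hence $\Lambda$ represents one of the two invariant laminations of $X$, which we call $\lambda$.

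Similarly, represent $Y$ by a map $y$ carrying $N$ onto a very thin neighborhood of $\tau_Y$, and put $M=y(\Lambda)$. The leaves of $M$ and $xM$ are $C^1$--close to paths in $\tau_Y$ and $\tau_X$, so $(M,xM)$ is taut. We can also arrange that
\begin{equation}\label{triple}
M\cap xM\cap x^2M=\emptyset.
\end{equation}
Indeed, $M\cap xM$ lies near the finite set $\tau_X\cap\tau_Y$. Perturb $\tau_Y$ beforehand so that the expanding map induced by $x$ on $\tau$ moves the projection of this set off itself.

\begin{lem}\label{shrink}
Let $g$ be a homeomorphism of $(F,\p)$ which preserves $\Lambda$ and agrees on $\Lambda$ with a map isotopic to the identity relative to $V$. Then $g$ is a limit of homeomorphisms $g'$ of $(F,\p)$ such that $x^{-n}g'x^n\to\Id$ as $n\to\infty$.
\end{lem}
\begin{proof}
The map $g$ preserves each basin and each leaf, and moves points a bounded length along the leaves. Write $N_j=x^j(N)$. Foliate the closure of $N\setminus N_1$ transversely to the ties and tangentially to the horizontal boundary. Pushing forward by the powers of $x$ gives a foliation $\CH$ of $N$ which contains $\Lambda$ and is mapped into itself by $x$.

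In each basin, the leaves of $\CH$ form a strip along each boundary leaf and a half-strip in each spike. The half-strip issues from a vertical side of $N$ and separates two of the strips. Use the ties to copy the action of $g$ on a boundary leaf to the leaves of the adjacent strip, and interpolate linearly across the half-strips. For large $j$ this extends $g|_\Lambda$ to an embedding of $N_j$ which moves points a bounded length along $\CH$. Extend it over the remaining discs to a homeomorphism $g_0$ of $(F,\p)$.

The map $k=g_0^{-1}g$ is the identity on $\Lambda$. We claim that it is a limit of maps which are the identity near $\Lambda$. Choose a tie segment $I$ crossing each spike very far out. Beyond $I$ the map $k$ is close to the identity, and $k(I)$ is a small arc with the same endpoints as $I$. By the Schoenflies theorem, a small change makes $k$ the identity on $I$ and beyond it. Now $k$ is supported in finitely many closed discs and fixes their boundaries. Conjugating by a slight shrinking of these discs proves the claim. So $g$ is a limit of maps $g'$ which agree with $g_0$ near $\Lambda$.

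Let $J$ be a segment of $\CH$ of bounded length, and let $i\le n$ be maximal with $J\subset N_i$. The segment $x^{-i}J$ has length $O(2^{-i})$. If $i<n$, it lies in a fixed compact subset of the basins. On that set the negative powers of $x$ are equicontinuous and converge to the sources. Hence the diameter of $x^{-n}J$ tends to $0$ uniformly in $J$. This deals with the points near $\Lambda$. Any other point lies, together with its image under $g'$, in a fixed compact subset of one basin, which $x^{-n}$ also shrinks.
\end{proof}

\subsection*{The other generators}
Complete $\alpha,\beta$ to standard generators of $\pi_1(S')$, replacing $\delta,\delta'$ by conjugates. For the rest of this section $a_i,b_i$, with $2\le i\le h-1$, represent the other handles of $S'$. The relation to be solved is \eqref{defect}, where $a_1,b_1$ now represent $\alpha,\beta$ and
\[w=[a_2,b_2]\cdots[a_{h-1},b_{h-1}]\,d\,d'^{-1}.\]
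(If orientations require it, exchange $d$ and $d'$.) The class $W$ of this word satisfies $WX=YXY^{-1}$, so it does not preserve $\lambda$. Hence one of its letters does not. Replacing the loop of $b_2$ by that of $b_2a_2$ if necessary, we may take this letter $s$ to be different from $a_2^{\pm1}$.

Write $w=s_1\cdots s_r$, and let $S_i$ be the class of $s_i$. Put $\mu_r=XY\lambda$ and $\mu_{i-1}=S_i\mu_i$, so that $\mu_0=Y\lambda$. The letters $d$ and $d'$ occur once each. We define $\nu$ and $\nu'$ to be the laminations on which they act in this chain.

Let $P$ be the union of the basins of the points of $\p$.

\begin{lem}\label{generators}
Assume that $d,d'$ fit. After conjugating them, we can choose homeomorphisms $a_i,b_i$ for $i\ge2$, equal to the identity near $\p$, such that:
\begin{enumerate}
\item $wx$ preserves $M$ and agrees on $M$ with a representative of $YXY^{-1}$;
\item every point of $F$ is taken into $P$ by a word in $x,d,d'$ and the $a_i,b_i$.
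\end{enumerate}
\end{lem}
\begin{proof}
Lemma~\ref{pair} gives a homeomorphism taking the geodesic pair $(\mu_0,\mu_r)$ to $(M,xM)$. Let $M_i$ be the image of $\mu_i$. Adjusting the homeomorphism outside $N$, we may assume that no $M_i$ contains a source. Any two of the $M_i$ form a taut pair. We want $s_iM_i=M_{i-1}$ for all $i$. Each $a_i$ or $b_i$ occurs twice in $w$, so it has to take one taut pair to another, and Lemma~\ref{pair} provides it. The same lemma conjugates $d$ and $d'$ into position. This gives (1), and we can make $a_i,b_i$ the identity near $\p$. We now obtain (2) without disturbing these conditions.

Since $s^{-1}\Lambda$ represents a filling lamination other than $\lambda$, each of its leaves crosses $\Lambda$. Thus the open set $s^{-1}P$ meets $\Lambda$. Choose an open set $U\subset N\cap s^{-1}P$ meeting $\Lambda$, and let $\CO=\bigcup_{n\in\BZ}x^nU$. Since $x$ contracts ties, $\CO$ contains a whole tie. By Lemma~\ref{tracks}(3) it contains a dense set of ties. So $\CO$ is dense in $F$, and $E=\Lambda\setminus\CO$ is compact and totally disconnected. Alter $b_2$ near the sources outside $\p$ so that it takes them into $\CO$. Every point outside $E$ is now taken into $P$ by a word not involving $a_2$.

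By \eqref{triple}, $M$ has a neighborhood $Q$ with $Q\cap xQ\cap x^2Q=\emptyset$. It suffices to arrange that $a_2E\subset Q$. Any point can then be moved out of $Q$ by a power of $x$, and out of $E$ by $a_2^{-1}$. We are free to compose $a_2$ with an isotopically trivial map preserving its target pair $(M,M')$.

Enclose this pair in boxes and bands, with the boxes and the bands of $M$ inside $Q$. The set $a_2E$ contains no arc. After subdividing, we may therefore assume that each band of $M'$ has a cross-cut missing $a_2E$. Slide along each band away from its cross-cut, until the part of $a_2E$ in the band lies in $Q$. What remains outside $Q$ is a compact subset of the complementary discs. Cover it by disjoint small discs whose boundaries miss $a_2E$. Shrink these and move them into $Q$ along arcs which avoid $\p$ and the rest of $a_2E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{meat}]
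Bounding is invariant under smooth conjugacy, and homeomorphisms of surfaces can be approximated by diffeomorphisms \cite{Munkres}. So we may assume that $d,d'$ fit and are placed as in Lemma~\ref{generators}. It is enough to take a sequence of contracting smooth pairs converging to $(d,d')$, and to show that all but finitely many bound.

Write $y^{-1}(wx)y=gx$. Lemma~\ref{shrink} applies to $g$. For $g'$ as in that lemma, put
\[a_1=(x^{-n}g'x^n)\,x,\qquad b_1=y\,(g'x)^{-n}x^n.\]
Then $b_1a_1b_1^{-1}=yg'xy^{-1}$ is close to $wx$, and $a_1$ is close to $x$ for large $n$. After smoothing, we obtain a sequence of systems containing the given pairs, with defects $\Delta\to\Id$. All the maps except $b_1$ converge to those of Lemma~\ref{generators}. For $i\ge2$ we keep $a_i,b_i$ equal to the identity on a fixed neighborhood of $\p$.

Cover $F$ by open sets $U_0,\dots,U_l$ as follows. The set $U_0$ contains $\p$ and has closure in $P$. For $j\ge1$, the closure of $U_j$ misses $\p$ and is taken into $P$ by a word $\omega_j$. By fragmentation \cite{EK} and relative smoothing \cite{Munkres}, we can write $\Delta=g_1\cdots g_lg_0$, where $g_j$ is smooth off $\p$, is supported in $U_j$, and tends to the identity. With $\hat a=g_0a_1$, the relation reads
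\[b_1a_1b_1^{-1}=w\,g_1\cdots g_l\,\hat a.\]

Regard the right side as a boundary word of the surface $S'\setminus\alpha$ with $l$ punctures, the $j$th surrounded by $g_j$. Choose a pure braid which moves the $j$th puncture along $\omega_j$. It induces an automorphism of the free group on these letters which fixes the boundary word. Let $K$ be the normal closure of $g_1,\dots,g_l$. The automorphism is the identity modulo $K$. It conjugates $\hat a,d,d'$ by elements of $K$, and it conjugates $g_j$ by an element of $\omega_jK$. Apply it to our maps, and absorb the conjugation of $a_1$ into $b_1$.

The elements of $K$ involved represent maps which tend to the identity and equal the identity on a fixed neighborhood of $\p$. So the new maps, apart from $b_1$, have the same limits as before. The new $a_i,b_i$ with $i\ge2$ are the identity on a fixed union $D$ of discs about $\p$. The new defect tends to the identity and is supported in a fixed compact subset of $P$. A fixed negative power of $x$ takes that set into any prescribed neighborhood of $\p$. By \eqref{drag} with $G=\Delta$, far enough along the sequence we may thus assume that the defect is supported deep inside $D$.

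Finally, make $a_1,b_1$ the identity near $\p$. Conjugate $d,d'$ near $\p$ so that both are the homothety of ratio $\frac12$ there. The defect now has compact support in the annuli $D\setminus\p$. Cancel its twisting by inserting Dehn twists in fundamental annuli of $d$, and absorb it using $a_2,b_2,a_3,b_3$.
\end{proof}

\section{Adding a marked point}\label{extra}
An irreducible $\rho_F$ need not send any simple closed curve to a pseudo-Anosov class, as the example of point-pushing suggests. We remedy this with one more marked point. By a \emph{component} of a mapping class we mean a component of the complement of its canonical reduction system. Purity applies to all the classes in this section.

\begin{lem}\label{grow}
Suppose that the marked point $p$ lies in a pseudo-Anosov component $R$ of $u$, and let $B$ be another class. For large even $n$, the class $Bu^n$ has a pseudo-Anosov component containing $R$ and $BR$.
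\end{lem}
\begin{proof}
Mapping classes act on the circle of geodesic rays issuing from the cusp $p$. Let $\lambda^\pm$ be the laminations of $u$ on $R$, and let $A^\pm$ be the finite sets of rays which run out the spikes of their complementary regions at $p$. By Nielsen's theory \cite{HT}, high powers of $u$ take the complement of any neighborhood of $A^-$ into any neighborhood of $A^+$.

We have $B\lambda^+\ne\lambda^-$, since otherwise $B$ would preserve $R$ and be nontrivial of finite order on it. Distinct minimal laminations have no asymptotic leaves, so $BA^+$ misses $A^-$. For large $n$, then, $\psi=u^nBu^n$ also takes the complement of a small neighborhood of $A^-$ into a small neighborhood of $A^+$. It has a periodic ray in each of these neighborhoods, and none elsewhere.

A periodic ray crosses the canonical reduction system of $\psi$ at most once. Otherwise, a lift of a power of $\psi$ would preserve two adjacent lifted components, together with two boundary lines or cusps of each. That power would be the identity on both components, with no twisting between them, contrary to the minimality of the reduction system.

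Our two periodic rays thus contain long segments which miss the reduction system and closely follow $\lambda^+$ and $\lambda^-$. Two such segments fill $R$, so $R$ lies in one component of $\psi$. This component is pseudo-Anosov, because $R$ contains rays which are not periodic. Conjugating by $u^n$ gives the same statement for $Bu^{2n}$. The component is invariant, so it also contains $Bu^{2n}R=BR$.
\end{proof}

Fix $p\in\p$, a small disc $D$ about $p$, and a second point $p'\in D$. Let $T$ be a Dehn twist about $\partial D$, of either handedness.

\begin{prop}\label{lift}
Either $\rho_F$ itself satisfies the hypotheses of Proposition~\ref{meat}, or the following holds with $V=\p\cup\{p'\}$. There are classes $Z,Z'$ supported outside $D$ such that, for every large $n$, some lift $\hat\rho$ satisfies those hypotheses and has $\hat\rho(\delta),\hat\rho(\delta')$ conjugate to $T^nZ,T^nZ'$ by pushes of $p'$.
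\end{prop}
\begin{proof}
Choose a nonseparating simple loop $\gamma$ in $S'$. If the image of $\rho_F$ is virtually cyclic, it is torsion-free and hence cyclic, and we choose $\gamma$ in the kernel.

Suppose first that $p$ lies in a pseudo-Anosov component of $\rho_F(\gamma)$. Choose a nonseparating simple loop for which such a component $R$ has maximal complexity. By Lemma~\ref{grow}, every dual loop preserves $R$. These loops generate $\pi_1(S')$, so $R$ is the whole piece, and we are in the first case.

Otherwise $p$ lies in a component $R$ on which $\rho_F(\gamma)$ is the identity. Since $\pi_1(S')$ is free, $\rho_F$ lifts to classes supported outside $D$, and we can take the lift of $\gamma$ to be the identity on $R$. Let $Z,Z'$ be the lifts of $\delta,\delta'$. Multiply this lift by $T^{n\iota}$, where $\iota$ is the intersection number with an arc which joins the two boundary components and misses $\gamma$.

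Let $u$ be the push of $p'$ along a loop filling $R$. It is pseudo-Anosov on $R\setminus p'$ by Kra's theorem \cite{Kra}, and it commutes with the lift of $\gamma$. We may therefore alter the lift by inserting a power of $u$ whenever a loop crosses $\gamma$. By Lemma~\ref{grow}, for a large power a loop dual to $\gamma$ has a pseudo-Anosov component containing $p$ and $p'$. As before, such a component of maximal complexity is invariant under the whole group. Its boundary curves must become inessential when $p'$ is forgotten. Such a curve would bound a disc containing $p'$ and just one other marked point. This disc would contain the component, which is impossible. So the component is all of $F\setminus V$. The image is not virtually cyclic, since it also contains the reducible class $\hat\rho(\delta)$, which has infinite order.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{proof}
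We have seen that \eqref{milnor} is necessary. For the converse, we construct the map $f$ of Proposition~\ref{glue}. Put $X=\rho(\alpha_1)$ and $\CC'=\rho(\beta_1)^{-1}\CC$. The class $X$ preserves each curve of $\CC$ and of $\CC'$, although these multicurves may cross. We use $\rho(\beta_1)$ to identify the pieces of $\CC'$ with those of $\CC$. The conditions on $d'$ then become conditions on $f$ on the pieces of $\CC'$.

Replace the points of $\z$ by boundary circles, add these to both $\CC$ and $\CC'$, and fix a hyperbolic metric with geodesic boundary. On each piece which falls under the second case of Proposition~\ref{lift}, the puncture $p$ corresponds to one side of a curve. Call such a side \emph{active}. Lift the curve to the imaginary axis in the upper half-plane, with the active side on the right, and use the coordinates
\[\varphi=\log\operatorname{Re}\zeta,\qquad t=\log|\zeta|-\varphi.\]
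The coordinate $\varphi$ is an angle modulo the length of the curve, and $t\to\infty$ at the curve. The \emph{vertical} lines $\varphi=\text{const}$ are geodesics spiralling onto the curve.

The class $Z$ or $Z'$ fixes $\partial D$ pointwise, and so it selects a lift $\tilde X$ of $X$ preserving this axis. By periodicity, $\tilde X$ changes $\log|\xi|$ by a bounded amount for $\xi\in\BR\setminus0$. We write $O(1)$ for quantities bounded in terms of these lifts and the metric alone. Choose the handedness of $T$ so that it changes the selected lift by one turn in the direction of increasing $\varphi$.

For each active side fix a multiple $H$ of the length of the curve which is large compared with $O(1)$. Then fix $n$ large compared with all the $H$. Propositions~\ref{lift} and~\ref{meat} now give a lamination on every piece of $\CC$ and of $\CC'$. Conjugating by pushes of $p'$, we may assume that the corresponding classes are $T^nZ$ and $T^nZ'$.

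\medskip\noindent\textbf{Step 1.} \emph{A homeomorphism which contracts the active sides.}

Define a geodesic lamination $L$ containing $\CC$ as follows. On a piece with no extra point, it contains the lamination $\nu$. On a piece with an extra point, the part of $\nu$ outside $D$ consists of finitely many families of parallel arcs. Then $L$ contains one leaf for each family, spiralling onto the active side at both ends. Define $L'\supset\CC'$ in the same way. Both laminations fill their pieces, so a curve of $\CC$ either belongs to $\CC'$ or is crossed by $L'$, and vice versa. Choose thickenings of the spiralling leaves of $L,L',XL,XL'$ which are vertical near their ends and agree on common leaves.

Let $r$ be supported in very thin collars of the active sides of the curves of $\CC\setminus\CC'$, where it is given by
\[r(\varphi,t)=(\varphi-\theta(t),\,t+\theta(t)).\]
Here $\theta$ is smooth and passes from $0$ to $H$, with positive derivative, across a \emph{transition annulus}. Define $r'$ likewise for $\CC'\setminus\CC$. If the collars are thin enough, $(r^{-1}L,r'^{-1}L')$ is $C^1$--close to $(L,L')$ and is taut. By Lemma~\ref{pair}, $X$ is represented by a homeomorphism $f$ which takes this pair to the geodesic pair $(XL,XL')$.

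Consider an active side of a curve of $\CC\setminus\CC'$. For large $t$, a lifted leaf of $r^{-1}L$ with far endpoint $\xi$ is the line $\varphi=\log\xi+H$. Its image is the line $\varphi=\log\tilde X\xi$. So $f$ changes $\varphi$ by $-H+O(1)$. A leaf of $L'$ with endpoints $\xi,\eta$ crosses the axis where $\varphi+t=\frac12\log|\xi\eta|$. So $f$ changes $\varphi+t$ by $O(1)$. It follows that $f$ increases $t$ by at least $1$ on a region $t\ge t_0$ beyond the transition annulus. The value $t_0$ depends only on the two pairs of laminations. The same holds for $\CC'\setminus\CC$. We may thus choose $f$ to match the thickenings, as in Lemma~\ref{pair}, up to the level $t_0+1$.

Near a common curve of $\CC$ and $\CC'$ all the leaves are vertical. On an active side of such a curve, we compose $f$ with a slide along the vertical lines through many full turns. This gives the same conclusions there. It changes the class of $f$ by Dehn twists along common curves, which we correct in Step~3.

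\medskip\noindent\textbf{Step 2.} \emph{The map $f$ is adapted on every piece.}

On a piece with no extra point, $f$ takes a geodesic lamination to a geodesic lamination, and so it fits. Consider a piece of $\CC$ with an extra point; the pieces of $\CC'$ are treated identically.

Changing $f$ on $t>t_0+1$ does not change its conjugacy class, as long as it still increases $t$. Keeping the images of the vertical arcs and of their thickenings, we can thus give it the form $(\varphi,t)\mapsto(\psi(\varphi),t+1)$ for large $t$. We can then make the increase in $t$ arbitrarily small beyond some level $t_1$, and use any continuous family of circle maps there. So among the limits of conjugates of $f$ are maps $d$ given for $t\ge t_1$ by
\[d(\varphi,t)=(\psi_t(\varphi),t),\qquad\psi_{t_1}=\psi,\]
where the family $\psi_t$ is ours to choose.

We draw a lamination $M$ representing $\nu$. On $t\le t_1$, place its families of arcs in the thickenings of the leaves of $r^{-1}L$, at parameters in $[\epsilon,2\epsilon]$ for a small $\epsilon$. Where a leaf of $L$ is also a leaf of $XL$, the strands of $M$ and $dM$ are disjoint, because $f$ divides the parameter by $4$. Thus $M$ and $dM$ have two kinds of crossings on $t\le t_1$. Those of the first kind lie near crossings of the geodesics of $L$ and $XL$. Those of the second kind lie in the transition annulus. There, as $t$ increases, the strand of $dM$ passes to the side of smaller $\varphi$. Call a crossing with this sign \emph{positive}.

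Continue $M$ vertically beyond $t_1$. Inside $D$ all the arcs of $\nu$ are parallel, since they separate $p$ from $p'$. Reparametrize the circle so that the strands of $M$ form two thin bundles. Beyond a level $t_2$, join these by a thin U--turn around $p'$, each strand having a single maximum of $t$. Up to a power of $T$, which we absorb in the marking, $M$ represents $\nu$.

Let $\tilde\psi$ be the lift of $\psi$ selected by $T^nZ$. Before the reparametrization, it moves every point forward by $n$ turns, up to an error of at most $H+O(1)$. By our choice of $n$ it moves every point forward by more than one turn, in either parametrization. On $[t_1,t_2]$, let $\psi_t$ interpolate linearly from $\tilde\psi$ to a small forward rotation, and let it be this rotation afterwards. Take the rotation larger than the width of the bundles, but much smaller than the U--turn. Then $d$ agrees on $M$ with a representative of $T^nZ$. All the crossings between $t_1$ and $t_2$ are positive. Beyond $t_2$, each U--turn of $M$ crosses each U--turn of $dM$ once. Following the two together, the strand of $dM$ enters on the side of larger $\varphi$ and leaves on the other side of the strand of $M$. So this crossing is positive too.

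Suppose that two lifted leaves bound a bigon. Between its corners they pass through the same lifts of the collar, in the same direction. Two lifted spiralling geodesics which cross have no end in a common lift of the collar. So neither corner is a crossing of the first kind, and both are positive. This is impossible, as the corners of a bigon have opposite signs. Hence $(M,dM)$ is taut, $d$ fits, and $f$ is adapted.

\medskip\noindent\textbf{Step 3.} \emph{Smoothing.}

Collapse the boundary circles back to points. Approximate $f$ by a diffeomorphism preserving $\CC$, $\CC'$ and $\z$. Restore the class $X$ by Dehn twists in very thin annuli about the common curves. Then compose with strong normal contractions supported very near $\CC$, $\CC'$ and $\z$, using product coordinates where two curves cross. On every piece of either multicurve, with its ends collapsed to points, these changes are as small as we like. The resulting diffeomorphism is contracting at all the punctures.

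Represent $\rho(\beta_1)$ by a diffeomorphism taking $\CC'$ to $\CC$. By Proposition~\ref{meat}, the hypothesis of Proposition~\ref{glue} holds, and so $\rho$ lifts. This proves Theorem~\ref{main}.\qed

\medskip
For Theorem~\ref{virtual}, pass to a finite cover of $S$ of genus at least $4$ on which $\rho$ acts trivially on $H_1(\Sigma;\BZ/3\BZ)$. Condition \eqref{milnor} holds on a finite cover if and only if it holds on $S$.\qed

\subsection*{Fiberwise double covers}
We recall the construction of $M_2$ from \cite{BCS}. Let $\Sigma$ be a closed hyperbolic surface with a free involution $\sigma$, and let $\pi\colon S\to\Sigma$ be its mod $2$ homology cover. Then $M_2$ is a double cover of $S\times\Sigma$ branched along the graphs of $\pi$ and $\sigma\pi$.

\begin{proof}[Proof of Theorem~\ref{AK}]
The monodromy $\rho$ of the product bundle with these two sections acts trivially on $H_1(\Sigma)$. We have $h\ge4$ and $|e_1(\rho)|=|e_2(\rho)|=2h-2$.

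Condition \eqref{milnor} was used only to choose the representation $\ell$ in Proposition~\ref{glue}. Identify a neighborhood of $z_j$ with $\BR^2/\{\pm1\}$, and choose $\ell$ with Euler number $e_j(\rho)/2$. Its action on the directions in the quotient has Euler number $e_j(\rho)$ and commutes with homotheties. The proof of that proposition applies unchanged to this model. It lifts $\rho$ to homeomorphisms which are smooth off $\z$ and, near $\z$, are induced by linear maps of $\BR^2$.

Each of these homeomorphisms has two lifts to the branched double cover of $\Sigma$. Both are diffeomorphisms commuting with the deck involution, and they are not isotopic to each other. Exactly one of them represents the monodromy of $M_2$. Choosing it gives a homomorphism, which is the holonomy of an invariant flat connection.
\end{proof}

\end{document}
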